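# Pair correlation of $\alpha n^2$ through interferences of divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all real numbers $\alpha$ for which the sequence $\alpha n^2$ modulo one has Poissonian pair correlation. The criterion is met by every $\alpha$ of Diophantine type less than $3$, hence by $\sqrt2$ and by all real algebraic irrationals. This proves the pair correlation conjecture of Rudnick and Sarnak for the squares. The proof treats the divisors of an integer as a train of wave packets, and shows that these packets interfere destructively for the integers that matter.

**Contents.** 1. Introduction. 2. The origin of the problem. 3. General setting and assumptions. 4. Analysis of the packets. 5. Counting the resonances.

## 1. Introduction

Write $\|x\|$ for the distance from $x$ to $\mathbb Z$. For $\alpha\in\mathbb R$ and $X>0$, put
$$R_\alpha(N,X):=\frac1N\,\#\Big\{1\le n_1<n_2\le N\ ;\ \|\alpha n_2^2-\alpha n_1^2\|\le \frac XN\Big\}.$$
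The sequence $(\alpha n^2)$ has *Poissonian pair correlation* if $R_\alpha(N,X)\to X$ for every $X>0$, as happens for independent uniform points. We want to decide for which $\alpha$ this holds.

Subsection 1.1 isolates the mechanism on a random example. Subsection 1.2 explains where it occurs in $R_\alpha$. These two subsections are motivation only. The results are stated in Subsection 1.3.

### 1.1. A toy model

Our elementary packet is the even function
$$K(x):=\tfrac14(1+|x|)e^{-|x|},\qquad \widehat K(t)=\int e^{-itx}K(x)\,dx=\frac1{(1+t^2)^2}. \tag{1.1}$$
Take $y_1,\dots,y_r$ independent and uniform in $[0,T]$, and superpose $2^r$ packets:
$$U(x):=\sum_{\sigma\in\{0,1\}^r}K(x-\sigma\cdot y),\qquad \mathbb E\,|\widehat U(t)|^2=\widehat K(t)^2\Big(2+2\,\frac{\sin tT}{tT}\Big)^r .$$
The last factor is $4^r$ at $t=0$, and it is of order $2^r$ when $|t|\ge r/T$. Up to powers of $r$, the slowly varying part of $U$ has height $2^r/T$, while the remainder has root mean square $(2^r/T)^{1/2}$.

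**Fact 1.** *If $2^r$ is much smaller than $T$, the packets are dispersed. If $2^r$ is much larger than $T$, they overlap, and only their mean survives at leading order.*

### 1.2. The arithmetic model

Factor $n_2^2-n_1^2=uv$. We must count the *resonances*, that is the pairs $(u,v)$ with $\|\alpha uv\|\le X/N$, for $u$ and $v$ of size $N$. When $u$ is fixed, this means counting lattice points in a region of bounded area, which yields no asymptotic formula. If instead $u\asymp N/P$ and $v\asymp PN$ with $P$ large, the area is of order $P$, and the count is a Riemann sum.

Both counts involve the same integers $n=uv$. Only the position of the divisor $u$ changes. We therefore let each divisor emit a packet,
$$U_n(x):=\sum_{d\mid n}K(x-\log d), \tag{1.2}$$
and we compare $U_n$ at two points which are $\log P$ apart.

Here the role of $T$ is played by $\log N$. A typical integer has about $(\log N)^{\log 2}$ divisors, so its packets are dispersed. A product of two typical integers has about $(\log N)^{\log4}$ divisors, and $\log 4>1$.

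**Fact 2.** *The integers which carry almost all resonances lie in the overlapping regime. Their packets interfere destructively, so the count may be moved along the hyperbolas $uv=n$.*

There is one exception. When $\alpha$ is very close to $a/q$, many multiples of $q$ resonate together.

**Fact 3.** *The lattice $q\mathbb Z$ supports a constructive contribution. It is the only obstruction to Poissonian behavior.*

### 1.3. Statement of main results

Let $\varphi$ be Euler's function and $\tau$ the divisor function. Define
$$\gamma(q):=\sum_{d\mid q}\frac{\varphi(d)}d,\qquad 1\le\gamma(q)\le\tau(q).$$

**Theorem 1.1 (Criterion for Poissonian pair correlation).** *Let $\alpha\in\mathbb R$. The sequence $(\alpha n^2)$ has Poissonian pair correlation if and only if*
$$\lim_{q\to\infty}\ \frac{q^2\,\|q\alpha\|}{\gamma(q)^3}=+\infty. \tag{1.3}$$

Sufficiency comes from an estimate which is uniform in $\alpha$.

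**Theorem 1.2 (Uniform estimate).** *There is an absolute constant $c>0$ with the following property. Let $X>0$, $\alpha\in\mathbb R$ and $N\ge3$. Let $a,q$ be coprime integers with $1\le q\le N^{3/2}$ and $|q\alpha-a|\le 2N^{-3/2}$. Then*
$$|R_\alpha(N,X)-X|\le C_X\big(\kappa+(\log N)^{-c}\big),\qquad \kappa:=\gamma(q)\min\Big\{\frac Nq,\ \frac1{(q^2|q\alpha-a|)^{1/3}}\Big\},$$
*where $C_X$ depends only on $X$.*

Such $a$ and $q$ always exist, by Dirichlet's theorem. Recall that $\alpha$ is *of type $\mu$* if $|\alpha-a/q|\gg q^{-\mu}$ for all fractions $a/q$.

**Corollary 1.3 (The Rudnick–Sarnak conjecture, and the exceptional set).**

1. *If $\alpha$ is of type $\mu<3$, then $R_\alpha(N,X)=X+O_{\alpha,X}((\log N)^{-c})$. By Roth's theorem, this covers all real algebraic irrationals.*
2. *For every irrational $\alpha$, there is a sequence $N_i\to\infty$ such that $R_\alpha(N_i,X)\to X$ for all $X>0$.*
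3. *The set of $\alpha$ for which $(\alpha n^2)$ fails to have Poissonian pair correlation has Hausdorff dimension $2/3$.*

Section 2 reviews earlier work. Section 3 reduces Theorem 1.2 to a counting statement. Section 4 proves the interference estimate, which is the main new step. Section 5 completes the proofs.

## 2. The origin of the problem

We first recall what was known about $R_\alpha$, and then note an analogy and identify the ideas that we borrow.

### 2.1. Level statistics

Berry and Tabor [2] predicted Poisson statistics for the energy levels of generic integrable systems. The sequence $\alpha n^2$ modulo one is among the simplest test cases.

Rudnick and Sarnak [15] proved that its pair correlation is Poissonian for almost every $\alpha$. Other proofs are due to Marklof and Strömbergsson [13] and to Heath-Brown [8], who also gave an algorithm producing admissible values of $\alpha$. None of these arguments applies to a prescribed number such as $\sqrt2$.

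The conjecture that it suffices for $\alpha$ to be of type $2+\varepsilon$ for all $\varepsilon>0$ goes back to [15, 16]. It is Conjecture 1 in [8]. The closest results that we know of are the following.

- For $\alpha$ of type $9/4$, Heath-Brown [8] obtained $R_\alpha(N,X)=X+O(X^{7/8})+O_\alpha(1/\log N)$ when $1\le X\le\log N$. This is an asymptotic formula only if $X\to\infty$.
- For types less than $3$, Hille [9] treated the wider windows $N^{-\sigma}$ with $\sigma<1$.
- For the same types, Truelsen [18] derived Poissonian pair correlation from a conjecture on divisors in arithmetic progressions.

In the other direction, the property fails if $|\alpha-a/q|\le 1/(4q^3)$ infinitely often [8]. The dimension of the exceptional set was known to lie between $2/3$ and $4/5$, see [1].

### 2.2. Accumulation of wave packets

Our scheme resembles that of Carles and Cheverry [4], who study a dispersive equation driven by an oscillating source.

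*Analogies.* In [4], each resonance emits a wave packet. The dispersed packets are discarded. The others overlap: they cancel away from a lattice, and on the lattice they add up to a Riemann sum. The effect has to be measured pointwise, because $L^2$ norms do not detect it. We sort our packets in the same way and meet the same difficulty. We need $U_n$ near one prescribed point, and a mean square bound is too weak for this.

*Differences.* Our packets are indexed by divisors, and their cancellation comes from the distribution of primes instead of Abel summation.

### 2.3. Concentration of divisors

Several arithmetic ingredients have precedents.

- The lattices of Subsection 5.2, the removal of common factors and the use of divisor sums in progressions appear in [8].
- Separating integers by their number of prime factors, in order to control divisors near $\sqrt n$, goes back to Erdős and to Hooley [10].
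- The function $\Delta$ of Section 4 is Hooley's [11]. Its study through high moments, and the bound $(\log N)^\varepsilon$ for its mean, are classical [7]; see [12] for a sharper bound. Oscillating variants are studied in [3].
- Flags of subspaces spanned by vertices of a cube are central in [6].

## 3. General setting and assumptions

Subsection 3.1 states the counting problem, and Subsection 3.2 lists the classical tools. Subsections 3.3 and 3.4 deal with the two kinds of resonances.

### 3.1. The counting problem

Fix $X>0$. We write $\mathcal L:=\log N$ and $\ell:=\log\log N$.

**Assumption 3.1 (Rational approximation).** *The number $\theta$ is real, the integers $a,q$ are coprime, and*
$$1\le q\le N^{3/2},\qquad \xi:=|q\theta-a|\le 8N^{-3/2}.$$

We put $\kappa:=\gamma(q)\min\{N/q,\,(q^2\xi)^{-1/3}\}$, with $1/0=+\infty$. Implied constants may depend on $X$ and on the auxiliary parameters $\varepsilon,s,J$ used below. They never depend on $\theta,a,q,N$. We take $N$ large in terms of $X,\varepsilon,s,J$. This is harmless, since Theorem 1.2 is trivial for bounded $N$.

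A *resonance* is a pair $(u,v)$ of positive integers with $\|\theta uv\|\le X/N$. For $n\geq 1$ with $\|\theta n\|<1/2$, let $k(n)$ be the integer nearest to $\theta n$, and put
$$g(n):=\gcd(n,k(n)).$$
We call $n$ *locked* if $k(n)/n=a/q$, and *free* otherwise. A resonance $(u,v)$ is locked or free according to the nature of $uv$.

**Proposition 3.2 (Equidistribution of resonances).** *There is an absolute $c>0$ such that, uniformly for convex sets $\mathcal C\subset[0,2]^2$, the number of resonances in $N\mathcal C$ is*
$$2XN|\mathcal C|+O\big(N(\kappa+\mathcal L^{-c})\big).$$

*Proof of Theorem 1.2 from Proposition 3.2.* Let $\mathcal C_0:=\{0<x<y,\ x+y\le2\}$, which has area $1$. The map $(n_1,n_2)\mapsto(n_2-n_1,n_2+n_1)$ is a bijection from $\{1\le n_1<n_2\le N\}$ onto the integer points $(u,v)\in N\mathcal C_0$ with $u\equiv v \pmod 2$. Moreover
$$\mathbf 1_{u\equiv v\ (2)}=1-\mathbf 1_{2\mid u}-\mathbf 1_{2\mid v}+2\,\mathbf 1_{2\mid u}\mathbf 1_{2\mid v}.$$
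After halving the even variables, we get four counts of resonances. They involve $\theta=\alpha,2\alpha,2\alpha,4\alpha$ and convex sets of areas $1,\frac12,\frac12,\frac14$.

For $\theta=b\alpha$, write $ba/q=a'/q'$ in lowest terms. Then $q'\mid q$ and $q'\ge q/4$, and $|q'\theta-a'|$ lies between $|q\alpha-a|$ and $4|q\alpha-a|$. Thus Assumption 3.1 holds, and $\kappa$ grows by a factor at most $4$. The main terms add up to $2XN(1-\frac12-\frac12+\frac12)=XN$. ∎

### 3.2. Classical tools

Besides the prime number theorem with its classical error term, we use three results.

**(S)** (Shiu [17]) Let $f$ be multiplicative, with $0\le f\le\tau$. If $\gcd(b,Q)=1$, $Q<y^{39/40}$ and $x^{1/40}<y\le x$, then, with an absolute constant,
$$\sum_{\substack{x-y<n\le x\\ n\equiv b\ (Q)}}f(n)\ll\frac{y}{\varphi(Q)\log x}\exp\Big(\sum_{p\le x}\frac{f(p)}p\Big).$$

**(E)** (Erdős [5]) Given $n$ nonzero real numbers, at most $\binom n{\lfloor n/2\rfloor}\le 2^n/\sqrt n$ of their subset sums take any given value.

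**(G)** Let $\Lambda\subset\mathbb R^2$ be a lattice of covolume $D\le1$, and let $\lambda\le1$ be the least sup norm of its nonzero vectors. Every rectangle $\mathcal R\subset[-3,3]^2$ contains $|\mathcal R|/D+O(1/\lambda)$ points of $\Lambda$. Also, a parallelogram of area $A$ centered at $0$ contains $O(1+A)$ primitive points of $\mathbb Z^2$.

For the first part of (G), take a reduced basis, with lengths $\lambda$ and $\lambda'\asymp D/\lambda$. If $\lambda'\le1$, then $O(\lambda'/D)$ cells meet the boundary of $\mathcal R$. Otherwise the count and the main term are both $O(1/\lambda)$. For the second part, either the integer points of the parallelogram are collinear, or there are $O(A)$ of them.

### 3.3. Locked resonances

**Lemma 3.3 (Size of the constructive contribution).** *If $AB\le9N^2$, there are $O(\kappa N)$ locked resonances with $u\le A$ and $v\le B$.*

*Proof.* For a locked resonance, $(uv,k(uv))=i(q,a)$ with $i\xi\le X/N$. Thus $q\mid uv$ and $uv\le Y_0:=Xq/(N\xi)$. Given $u$, the integer $v$ is a multiple of $q/\gcd(u,q)$. The count is therefore at most
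$$\frac1q\sum_{u\le A}\gcd(u,q)\,\min(B,Y_0/u).$$
We have $\sum_{u\le x}\gcd(u,q)=\sum_{d\mid q}\varphi(d)\lfloor x/d\rfloor\le\gamma(q)x$. Bounding the minimum by $B$ gives $9\gamma(q)N^2/q$. Bounding it by $B^{2/3}(Y_0/u)^{1/3}$ and summing by parts gives
$$\ll\gamma(q)\,q^{-1}(AB)^{2/3}\,Y_0^{1/3}\ll N\gamma(q)(q^2\xi)^{-1/3}. \qquad∎$$

### 3.4. Free resonances

For $Y>0$ and $0<\rho<1/2$, define
$$\mathcal B(Y,\rho):=\{1\le n\le Y\ ;\ \|\theta n\|\le\rho,\ n\text{ is free}\},\qquad Z:=\min(Y/q,\ \rho/\xi).$$

**Lemma 3.4 (Decomposition into progressions).** *For $n\in\mathcal B(Y,\rho)$, the integer $\delta:=an-qk(n)$ satisfies $1\le|\delta|\le2Y\rho/Z$. The integers $n$ with a given $\delta$ satisfy $an\equiv\delta\pmod q$ and lie in an interval of length $2qZ$. In particular,*
$$\#\mathcal B(Y,\rho)\ll Y\rho\,(1+1/Z). \tag{3.1}$$

*Proof.* Since $n$ is free, $\delta\ne0$. The identity $\delta=n(a-q\theta)+q(\theta n-k(n))$ gives $|\delta|\le Y\xi+q\rho\le2Y\rho/Z$. Two points $(n,k(n))$ with the same $\delta$ differ by $i(q,a)$, where $|i|q\le Y$ and $|i|\xi\le2\rho$. Hence $|i|\le2Z$. ∎

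We mostly work in the range
$$N^{15/8}\le Y\le N^3,\qquad N^{-9/8}\le\rho<1/2. \tag{3.2}$$

**Lemma 3.5 (Sieve bound).** *Assume (3.2). Let $\mathcal Q$ be a set of primes. Put $f(n):=\tau(n)$ if $n$ has no prime factor in $\mathcal Q$, and $f(n):=0$ otherwise. For $m\le N^{1/4}$ coprime to $q$,*
$$\sum_{n\in\mathcal B(Y,\rho),\ m\mid n}f(n/m)\ll\frac{Y\rho\,\ell^2}{m\,\mathcal L}\exp\Big(\sum_{p\le N^4,\ p\notin\mathcal Q}\frac2p\Big).$$

*Proof.* Denote the exponential by $\mathcal E$. Note that $Z\ge N^{3/8}/8$.

Fix $\delta$ and put $d:=\gcd(\delta,q)$. By Lemma 3.4, $n=mdn'$, where $n'$ belongs to one reduced class modulo $q/d$. Moreover $n'$ lies in an interval $(x-y,x]$ with $y:=3qZ/(md)$ and $y\le x\le N^4$. Since $y\ge N^{1/9}q/d$, the conditions of (S) are met.

We have $f(dn')\le\tau(d)f(n')$, and $Q/\varphi(Q)\ll\ell$ for $Q\le q$. Thus this value of $\delta$ contributes
$$\ll\tau(d)\,\frac{Z\ell}{m\mathcal L}\,\mathcal E .$$
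Finally, with $M:=2Y\rho/Z$,
$$\sum_{1\le|\delta|\le M}\tau(\gcd(\delta,q))\le2M\sum_{d\mid q}\frac1d\ll M\ell. \qquad∎$$

## 4. Analysis of the packets

We now study the sums $U_n$ of (1.2). Subsection 4.1 sorts the prime factors by size. Subsection 4.2 estimates high moments. Subsection 4.3 applies the result to free resonances, and Subsection 4.4 controls the integers that will be discarded.

### 4.1. Decomposition into scales

Let $s\ge2$ be an even integer, and let $\|\cdot\|_s$ be the norm of $L^s(\mathbb R)$. The superscript $(\iota)$, with $\iota\in\{0,1\}$, denotes the derivative of order $\iota$. By the triangle inequality,
$$\|U_n^{(\iota)}\|_s\le\tau(n),\qquad \|U_{mn'}^{(\iota)}\|_s\le\tau(n')\,\|U_m^{(\iota)}\|_s\quad\text{if }\gcd(m,n')=1. \tag{4.1}$$
Hooley's function is $\Delta(n):=\max_x\#\{d\mid n\ ;\ x<\log d\le x+1\}$. It satisfies
$$\Delta(n)\ll\|U_n\|_s,\qquad \Delta(mn)\le\tau(m)\Delta(n)\quad\text{for all }m,n. \tag{4.2}$$
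The first bound holds because $K$ is positive and continuous. The second holds because each divisor of $mn$ is a divisor of $m$ times a divisor of $n$.

Fix an integer $J\ge3$ and put $h:=\ell/J$. For $1\le j\le J-2$, define
$$\mathcal P_j:=\{p\nmid q\ ;\ e^{jh}<\log p\le e^{(j+1)h}\},\qquad H_j:=\sum_{p\in\mathcal P_j}\frac1p,\qquad \mathcal P:=\bigcup_j\mathcal P_j .$$
Every $p\in\mathcal P$ satisfies $\mathcal L^{1/J}<\log p\le\mathcal L^{1-1/J}$. The prime number theorem and partial summation give
$$\sum_{p\in\mathcal P_j}p^{-1-it}=\int_{e^{jh}}^{e^{(j+1)h}}e^{-ity}\,\frac{dy}y+o(1),\qquad\text{uniformly for }|t|\le s\mathcal L^{2s}.$$
Indeed, the error is $O((1+|t|)\exp(-c'\mathcal L^{1/(2J)}))$ for some $c'>0$, and the primes dividing $q$ account for $O(\mathcal L\exp(-\mathcal L^{1/J}))$. Taking $t=0$, or integrating by parts, we obtain
$$H_j=h+o(1),\qquad \Big|\sum_{p\in\mathcal P_j}p^{-1-it}\Big|\le3\quad\text{if } e^{-jh}\le|t|\le s\mathcal L^{2s}. \tag{4.3}$$

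### 4.2. Constructive and destructive frequencies

Let $E\subset\mathbb R^s$ be a linear subspace containing $\mathbf 1=(1,\dots,1)$. Let $\pi(E)$ be the proportion of the points of $\{0,1\}^s$ which lie in $E$. Let $z(E)$ be the number of coordinate vectors which lie in $E$. Define
$$\Theta_\iota(r):=\max_E\ \pi(E)^r\,e^{-h(\dim E-1+\iota z(E))}.$$
For $\mathbf r=(r_1,\dots,r_{J-2})$, let $\mathcal M(\mathbf r)$ be the set of squarefree integers with exactly $r_j$ prime factors in $\mathcal P_j$ for each $j$, and no other prime factors.

**Lemma 4.1 (Moments of a superposition).** *There is $C=C(s)$ such that, uniformly in $\mathbf r$,*
$$\Sigma_\iota(\mathbf r):=\sum_{m\in\mathcal M(\mathbf r)}\frac{\|U_m^{(\iota)}\|_s}m\ll\Big(\mathcal L^{-2}+\prod_j\Theta_\iota(r_j)^{1/s}\Big)\prod_j\frac{(2h+C)^{r_j}}{r_j!}.$$

*Proof.* For each $j$, draw $r_j$ primes from $\mathcal P_j$, the prime $p$ having probability $1/(H_jp)$. All draws are independent. Let $\mu$ be the convolution, over the drawn primes, of the measures $\frac12(\delta_0+\delta_{\log p})$. Put $F:=K^{(\iota)}*\mu$.

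If the primes are distinct and have product $m$, then $U_m^{(\iota)}=2^{\sum r_j}F$. Each $m\in\mathcal M(\mathbf r)$ comes from $\prod r_j!$ ordered draws. By positivity and Hölder's inequality,
$$\Sigma_\iota(\mathbf r)\le\big(\mathbb E\|F\|_s^s\big)^{1/s}\prod_j\frac{(2H_j)^{r_j}}{r_j!}. \tag{4.4}$$

Let $\Pi:=\{t\in\mathbb R^s\,;\ \mathbf 1\cdot t=0\}$, with the measure $dt=dt_1\cdots dt_{s-1}$. Since $F$ is real and $s$ is even, Fourier inversion and independence give
$$\mathbb E\|F\|_s^s=(2\pi)^{1-s}\int_\Pi\ \prod_{i=1}^s\widehat{K^{(\iota)}}(t_i)\ \prod_j\chi_j(t)^{r_j}\,dt,$$
where
$$\chi_j(t):=\frac1{2^sH_j}\sum_{\sigma\in\{0,1\}^s}\ \sum_{p\in\mathcal P_j}p^{-1-i\sigma\cdot t}.$$
We have $|\chi_j|\le1$, and (1.1) gives
$$|\widehat{K^{(\iota)}}(t_i)|\le\frac{\min(1,|t_i|)^\iota}{1+t_i^2}. \tag{4.5}$$
Hence the region where some $|t_i|$ exceeds $\mathcal L^{2s}$ contributes $O(\mathcal L^{-2s})$.

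For the remaining $t$, we record the vertices which interfere constructively at scale $j$:
$$E_j(t):=\operatorname{span}\big\{\sigma\in\{0,1\}^s\ ;\ |\sigma\cdot t|<e^{-jh}\big\}.$$
These spaces form a flag $E_1\supset\dots\supset E_{J-2}\ni\mathbf 1$, and there are $O(1)$ possible flags. The bound (4.3) applies to each vertex outside $E_j(t)$. Since $\pi(E)\ge2^{-s}$, we get
$$|\chi_j(t)|\le\pi(E_j(t))+3/H_j\le\pi(E_j(t))\,(1+2^{s+2}/h). \tag{4.6}$$

Fix a flag, and consider the points $t$ which produce it. Any fixed vector $b\in E_j$ satisfies $|b\cdot t|\ll e^{-jh}$, because there are finitely many possible spanning sets of vertices.

Choose a basis $b_0=\mathbf 1,b_1,\dots,b_{s-1}$ of $\mathbb R^s$ such that each $E_j$ is spanned by an initial segment, and such that the vectors outside $E_1$ are coordinate vectors. The forms $b_i\cdot t$, for $i\ge1$, are coordinates on $\Pi$.

- If $b_i$ belongs to exactly $\nu\ge1$ of the spaces $E_j$, its coordinate lies in an interval of length $O(e^{-\nu h})$. The product of these lengths is $O(\prod_je^{-h(\dim E_j-1)})$.
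- The other coordinates are components of $t$. We integrate them against the denominators in (4.5), at a cost $O(1)$.
- If the $i$-th coordinate vector belongs to exactly $\nu$ of the spaces, then $\min(1,|t_i|)\ll e^{-\nu h}$. The numerators in (4.5) therefore give $O(\prod_je^{-\iota hz(E_j)})$.

Combining these bounds with (4.6) and summing over the flags, we find
$$\mathbb E\|F\|_s^s\ll\mathcal L^{-2s}+\prod_j(1+2^{s+2}/h)^{r_j}\,\Theta_\iota(r_j).$$
Insert this in (4.4) and use $H_j=h+o(1)$. ∎

**Lemma 4.2 (Gain in the overlapping regime).** *For all $r\ge0$,*
$$\Theta_0(r)^{1/s}\le e^{h/s}\,(2^{-r}+e^{-h}). \tag{4.7}$$
*If $s=66$ and $r\ge1.98\,h$, then*
$$\Theta_1(r)^{1/s}\le e^{-h-h/660}. \tag{4.8}$$

*Proof.* Let $\nu:=s-\dim E$. A point of $E$ is determined by a suitable set of $\dim E$ coordinates, so $\pi(E)\le2^{-\nu}$; this is an observation of Odlyzko [14]. It follows that
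$$\pi(E)^re^{-h(\dim E-1)}\le e^h\,(2^{-r})^\nu(e^{-h})^{s-\nu},$$
which proves (4.7).

For (4.8), it is enough to show that
$$\psi:=1.98\log\pi(E)+\nu+1-z(E)\le-1/10 .$$
Note that $1.98\log2>1.37$. If $z(E)\ge2$, then $\psi\le-0.37\nu-1$.

If $z(E)\le1$, choose a linear form which vanishes on $E$ and is nonzero on $65$ coordinate vectors. By (E), $\pi(E)\le65^{-1/2}<2^{-3}$. Thus $\pi(E)\le2^{-\nu'}$ with $\nu':=\max(\nu,3)$, and $\psi\le1-0.37\nu'\le-0.11$. ∎

### 4.3. The overlapping regime

Let $\Omega_j(n)$ be the number of prime factors of $n$ in $\mathcal P_j$, counted with multiplicity.

**Definition 4.3 (Rich and poor integers).** Take $J=10^4$. An integer $n$ is *rich* if $\Omega_j(n)\ge1.98\,h$ for all $j$. An integer $u$ is *poor* if $\Omega_j(u)<0.99\,h$ for some $j$.

If $uv$ is not rich, then $u$ or $v$ is poor.

**Proposition 4.4 (Destructive interference).** *Assume (3.2). For every $\varepsilon>0$,*
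$$\sum_{n\in\mathcal B(Y,\rho)}\Delta(n)\ll Y\rho\,\mathcal L^{\varepsilon}. \tag{4.9}$$
*Moreover,*
$$\sum_{n\in\mathcal B(Y,\rho),\ n\text{ rich}}\|U_n'\|_{66}\ll Y\rho\,\mathcal L^{-1/1000}. \tag{4.10}$$

*Proof.* We begin with arbitrary $s$ and $J$, and we estimate sums of $\|U_n^{(\iota)}\|_s$. Write $n=mn'$, where $m$ collects the prime factors of $n$ which lie in $\mathcal P$.

Suppose first that $m>N^{1/4}$ or that $m$ is not squarefree. All primes in $\mathcal P$ are below $N^{1/8}$. So $m$ has a divisor $m_1\le N^{1/4}$ which either exceeds $N^{1/8}$ or is the square of a prime. Use $\|U_n^{(\iota)}\|_s\le\tau(m_1)\tau(n/m_1)$ and Lemma 3.5 with $\mathcal Q=\emptyset$. These integers $n$ contribute
$$\ll Y\rho\,\ell^2\mathcal L\sum_{m_1}\frac{\tau(m_1)}{m_1}.$$
In the last sum, the squares of primes give $O(\exp(-\mathcal L^{1/J}))$. For the other terms, put $\beta:=\mathcal L^{-1+1/J}$, so that $p^\beta\le e$ on $\mathcal P$. They give at most
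$$N^{-\beta/8}\prod_{p\in\mathcal P}(1-e/p)^{-2}\ll\mathcal L^6\exp(-\mathcal L^{1/J}/8).$$
This first case therefore contributes $O(Y\rho/\mathcal L)$.

For the other $n$, use (4.1) and Lemma 3.5 with $\mathcal Q=\mathcal P$. By (4.3) and Mertens' theorem,
$$\sum_{p\le N^4,\ p\notin\mathcal P}\frac2p=4h+O(1).$$
Their contribution is thus
$$\ll Y\rho\,\ell^2\,\mathcal L^{-1+4/J}\sum_{\mathbf r}\Sigma_\iota(\mathbf r). \tag{4.11}$$
We apply Lemma 4.1. Its term $\mathcal L^{-2}$ adds $O(1)$ to the sum over $\mathbf r$.

Take $\iota=0$. Since
$$\sum_{r\ge0}\frac{(2h+C)^r}{r!}\,(2^{-r}+e^{-h})\ll e^h,$$
the bound (4.7) gives $\sum_{\mathbf r}\Sigma_0(\mathbf r)\ll\mathcal L^{1+1/s}$. Choose $s$ and $J$ with $1/s+4/J<\varepsilon$. Then (4.9) follows from (4.2) and (4.11).

Now take $\iota=1$, $s=66$ and $J=10^4$. For rich $n$, only the vectors $\mathbf r$ with all $r_j\ge1.98\,h$ occur in (4.11). By (4.8), their sum is
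$$\ll1+\prod_je^{2h}\,e^{-h-h/660}\ll\mathcal L^{1-1/660}.$$
Since $1/660-4/J>1/1000$, we obtain (4.10). ∎

### 4.4. The dispersive regime and the common factors

**Lemma 4.5 (Poor integers are rare).** *Let $c_1:=10^{-9}$. For $N\le x\le N^2$, there are $O(x\mathcal L^{-c_1})$ poor integers up to $x$.*

*Proof.* By (S) with $Q=1$ and $y=x$, we have $\sum_{u\le x}0.99^{\Omega_j(u)}\ll xe^{-0.01h}$. So the number of $u\le x$ with $\Omega_j(u)<0.99\,h$ is
$$\ll x\exp\big(-h(0.01+0.99\log0.99)\big).$$
Here $0.01+0.99\log 0.99>10^{-5}$ and $h=10^{-4}\ell$. It remains to sum over $j$. ∎

From now on, $\mathcal B:=\mathcal B(9N^2,X/N)$.

**Lemma 4.6 (Large common factors are rare).** *For $1\le G\le\mathcal L$ and $\varepsilon>0$,*
$$\sum_{n\in\mathcal B,\ g(n)\ge G}\Delta(n)\ll N\mathcal L^\varepsilon G^{-1/2}.$$

*Proof.* If $n\in\mathcal B$ and $g(n)=g$, then $n/g\in\mathcal B(9N^2/g,\,X/(gN))$.

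For $g\le N^{1/10}$, these parameters satisfy (3.2). By (4.2) and (4.9), such values of $g$ contribute
$$\ll N\mathcal L^\varepsilon\sum_{g\ge G}\frac{\tau(g)}{g^2}\ll N\mathcal L^\varepsilon G^{-1/2}.$$

For $N^{1/10}<g\le9N^2$, we use (3.1), where $Z\gg N^{1/2}/g$. There are $O(Ng^{-2}+N^{1/2}g^{-1})$ integers $n$ for each $g$, hence $O(N^{9/10})$ in total. Each of them has $\Delta(n)\le\tau(n)\ll N^{1/20}$. ∎

## 5. Counting the resonances

In Subsection 5.1, we move the count along the hyperbolas. In Subsection 5.2, we evaluate the moved count and prove Proposition 3.2. Subsection 5.3 contains the proofs of Theorem 1.1 and Corollary 1.3.

Put
$$P:=\mathcal L^{c_1/4},\qquad \eta:=P^{-1/4}.$$
Let $w$ be a smooth function with values in $[0,1]$, supported in $[\eta,3]^2$. We assume that its derivatives of order $i\le4$ are $O(\eta^{-i})$, and that its variation on each horizontal or vertical line is at most $2$. Define
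$$\mathcal V(w):=\sum_{(u,v)\text{ resonance}}w\Big(\frac uN,\frac vN\Big),\qquad w_P(x,y):=w(Px,y/P).$$

Two remarks apply to both $\mathcal V(w)$ and $\mathcal V(w_P)$. First, the locked resonances contribute $O(\kappa N)$, by Lemma 3.3, and the free ones have $uv\in\mathcal B$. Second, $\log u$ is confined to an interval of length $\log(3/\eta)\ll\ell$, so each product $n$ arises $O(\ell\Delta(n))$ times.

### 5.1. Transport along the hyperbolas

**Proposition 5.1 (Invariance of the count).** *We have $\mathcal V(w)-\mathcal V(w_P)=O(N(\kappa+\eta))$.*

*Proof.* Only free resonances need attention. We sort them according to $n=uv\in\mathcal B$.

*Dispersed packets.* Suppose that $n$ is not rich. We bound its contribution to each of the two sums separately. By Lemma 4.6 with $\varepsilon$ small, the resonances with $g(n)\ge P$ contribute
$$\ll\ell N\mathcal L^\varepsilon P^{-1/2}\ll\eta N.$$

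Now let $g(n)<P$. Both $u$ and $v$ are at most $3PN$, and one of them, say $u$, is poor. By Lemma 4.5, there are $O(PN\mathcal L^{-c_1})$ choices for it.

Given $u$, the point $(v,k(n))$ lies in the parallelogram $|v|\le3PN$, $|\theta uv-k|\le X/N$, whose area is $12PX$. Since $\gcd(v,k(n))$ divides $g(n)$, this point equals a primitive point of the parallelogram times a positive integer less than $P$. By (G), there are $O(P^2)$ possibilities. The total is $O(P^3N\mathcal L^{-c_1})=O(N/P)$.

*Overlapping packets.* Suppose that $n$ is rich. Put
$$W_n(x):=w(e^x/N,\ ne^{-x}/N),\qquad \Phi_n:=(1-\partial_x^2)^2W_n .$$
Then $W_n=\Phi_n*K$, by (1.1). The function $\Phi_n$ is $O(\eta^{-4})=O(P)$, and it is supported in an interval of length $O(\ell)$. Since $K$ is even,
$$I_n(y):=\sum_{d\mid n}W_n(\log d+y)=\int\Phi_n(x)\,U_n(x-y)\,dx .$$
The integer $n$ contributes $I_n(0)$ to $\mathcal V(w)$, and $I_n(\log P)$ to $\mathcal V(w_P)$. By Hölder's inequality,
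$$|I_n(0)-I_n(\log P)|\le(\log P)\,\|\Phi_n\|_{66/65}\,\|U_n'\|_{66}\ll\ell^2P\,\|U_n'\|_{66}.$$
By (4.10), the sum over all rich $n\in\mathcal B$ is $\ll\ell^2PN\mathcal L^{-1/1000}\ll\eta N$. ∎

### 5.2. The Riemann sum

**Proposition 5.2 (Value of the transported count).** *We have*
$$\mathcal V(w_P)=2XN\iint w+O(N(\kappa+\eta)).$$

*Proof.* For $\eta N/P\le u\le3N/P$, consider the lattice
$$\Lambda_u:=\Big\{\Big(\frac v{PN},\ \frac{N(\theta uv-k)}X\Big)\ ;\ (v,k)\in\mathbb Z^2\Big\}.$$
Its covolume is $1/(PX)\le1$. Let $\lambda_u$ be the least sup norm of its nonzero vectors.

The contribution of $u$ to $\mathcal V(w_P)$ is the sum of $w(Pu/N,y)$ over the points $(y,y')\in\Lambda_u$ with $|y'|\le1$. Apply (G) to the rectangles $[0,y]\times[-1,1]$, and sum by parts. Since the variation of $w$ is bounded, this contribution equals
$$2PX\int w(Pu/N,y)\,dy+O(1/\lambda_u).$$
The main terms form a Riemann sum in $u$, equal to $2XN\iint w+O(P)$.

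It remains to bound $\sum_u1/\lambda_u$. The terms with $1/\lambda_u\le2P^{3/4}$ contribute $O(NP^{-1/4})=O(\eta N)$.

For any other $u$, let $(v_0,k_0)$ give a shortest vector. Since $N/X>1$, we have $v_0\ne0$, and we may take $v_0\ge1$. Consider the integers $i$ with $1/(2\lambda_u)\le i\le1/\lambda_u$. There are $\gg1/\lambda_u$ of them. Each gives a resonance $(u,iv_0)$ with
$$iv_0\le PN,\qquad k(uiv_0)=ik_0,\qquad g(uiv_0)\ge i\ge P^{3/4}.$$
All these resonances are distinct. By Lemma 3.3, the number of locked ones is $O(\kappa N)$. By Lemma 4.6, the number of free ones is
$$\ll\ell N\mathcal L^\varepsilon P^{-3/8}\ll\eta N. \qquad∎$$

*Proof of Proposition 3.2.* Let $\mathcal C':=\mathcal C\cap[4\eta,2]^2$. Its outer and inner parallel sets at distance $\eta$ are convex. Convolve their indicator functions with a mollifier supported in the disc of radius $\eta/2$. This produces weights $w^\pm$ of the above kind, with
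$$w^-\le\mathbf 1_{\mathcal C'}\le w^+,\qquad \iint w^\pm=|\mathcal C|+O(\eta).$$
By Propositions 5.1 and 5.2, the set $N\mathcal C'$ contains $2XN|\mathcal C|+O(N(\kappa+\eta))$ resonances.

The other resonances of $N\mathcal C$ satisfy $u,v\le2N$ and $n=uv\le8\eta N^2$. The number of locked ones is $O(\kappa N)$. Given a free $n$, we have $n/(2N)\le u\le2N$. This leaves $O(\ell\Delta(n))$ choices of $u$ if $n>N^2\mathcal L^{-2}$, and $O(\mathcal L\Delta(n))$ choices otherwise. Applying (4.9) with $Y=8\eta N^2$ and with $Y=N^2\mathcal L^{-2}$, we get a total
$$\ll N\mathcal L^\varepsilon(\ell\eta+\mathcal L^{-1})\ll N\eta^{1/2}.$$
The proposition follows, with $c=c_1/32$. ∎

This completes the proof of Theorem 1.2.

### 5.3. Constructive interferences and the criterion

*Proof of Theorem 1.1.* Assume (1.3). Then $\alpha$ is irrational. For each $N$, Dirichlet's theorem provides $a,q$ as in Theorem 1.2, and $q\to\infty$ with $N$. By (1.3), $\kappa\to0$. Hence $R_\alpha(N,X)\to X$.

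Conversely, suppose that there is $A>0$ such that
$$q^2\|q\alpha\|\le A\,\gamma(q)^3$$
along a sequence $q\to\infty$. After extraction, $\gamma(q)$ either is bounded or tends to infinity. Let $\varepsilon>0$ be small and fixed.

*The case where $\gamma(q)$ is bounded.* Then $q^2\|q\alpha\|\le A'$ for some $A'$. Take $N:=\lfloor\varepsilon q\rfloor$. Each number $\alpha(n_2^2-n_1^2)$ lies within $N^2\|q\alpha\|/q\le A'\varepsilon^3/N$ of the lattice $q^{-1}\mathbb Z$. The mesh of this lattice is at least $\varepsilon/(2N)$. If $A'\varepsilon^3<\varepsilon/8$, it follows that
$$R_\alpha(N,\varepsilon/8)=R_\alpha(N,\varepsilon/4).$$
This excludes Poissonian behavior.

*The case where $\gamma(q)\to\infty$.* Take $N:=\lfloor\varepsilon q/\gamma(q)\rfloor$, which tends to infinity. Consider the pairs $(n_1,n_2)=(v-u,v+u)$ with
$$1\le u\le N/4<v\le N/2,\qquad q\mid uv .$$
They satisfy $\|\alpha(n_2^2-n_1^2)\|\le N^2\|q\alpha\|/q\le A\varepsilon^3/N$.

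Put $D:=8q/N$. If $\gcd(u,q)\ge D$, there are at least $N\gcd(u,q)/(8q)$ choices of $v$. Expanding $\gcd(u,q)=\sum_{d\mid u,\,d\mid q}\varphi(d)$, we obtain
$$R_\alpha(N,A\varepsilon^3)\ge\frac1{8q}\sum_{\substack{d\mid q\\ D\le d\le q/D}}\varphi(d)\Big\lfloor\frac N{4d}\Big\rfloor\ge\frac N{64q}\sum_{\substack{d\mid q\\ D\le d\le q/D}}\frac{\varphi(d)}d .$$

Let $\omega$ be the number of primes dividing $q$. We have $(3/2)^\omega\le\gamma(q)$ and $D\le16\gamma(q)/\varepsilon$. By the symmetry $d\mapsto q/d$, the number of divisors omitted from the last sum is at most
$$2D^{1/2}\prod_{p\mid q}(1-p^{-1/2})^{-1}\le2D^{1/2}e^{O(\sqrt\omega)}=o(\gamma(q)).$$
So the last sum is $(1-o(1))\gamma(q)$, and $R_\alpha(N,A\varepsilon^3)\ge\varepsilon/64-o(1)$. This excludes Poissonian behavior once $64A\varepsilon^2<1$. ∎

*Proof of Corollary 1.3.*

(1) In Theorem 1.2, the type condition forces $q\gg N^{3/4}$ and $\kappa\ll\tau(q)\,q^{-(3-\mu)/3}$. So $\kappa$ is bounded by a negative power of $N$.

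(2) Let $a/q$ run through the convergents of $\alpha$, and take $N:=\lceil q^{2/3}\rceil$. For large $q$, Theorem 1.2 applies, with $\kappa\le\tau(q)N/q\to0$.

(3) Let $\mathcal W_\mu$ be the set of $\alpha$ such that $\|q\alpha\|\le q^{1-\mu}$ for infinitely many $q$. By Theorem 1.1, the exceptional set contains $\mathcal W_3$, and it is contained in $\mathcal W_\mu$ for every $\mu<3$. By the Jarník–Besicovitch theorem, $\mathcal W_\mu$ has dimension $2/\mu$ for $\mu\ge2$. ∎

**Remark 5.3 (About the constants).** The exponent $c$ is very small and has not been optimized. The numerical input that cannot be dispensed with is $2\log2>1$, which enters in Lemma 4.2.

**Remark 5.4 (About higher correlations).** The proof relies on the factorization $n_2^2-n_1^2=uv$. It does not address the higher correlations and the gap distribution considered in [16], nor the sequences $\alpha n^d$ with $d\ge3$.

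## References

[1] C. Aistleitner, G. Larcher, M. Lewko, *Additive energy and the Hausdorff dimension of the exceptional set in metric pair correlation problems*, Israel J. Math. 222 (2017).

[2] M. V. Berry, M. Tabor, *Level clustering in the regular spectrum*, Proc. Roy. Soc. London A 356 (1977).

[3] R. de la Bretèche, G. Tenenbaum, *Oscillations localisées sur les diviseurs*, J. London Math. Soc. 85 (2012).

[4] R. Carles, C. Cheverry, *Turbulent effects through quasi-rectification*, arXiv:1906.11704.

[5] P. Erdős, *On a lemma of Littlewood and Offord*, Bull. Amer. Math. Soc. 51 (1945).

[6] K. Ford, B. Green, D. Koukoulopoulos, *Equal sums in random sets and the concentration of divisors*, Invent. Math. 232 (2023).

[7] R. R. Hall, G. Tenenbaum, *Divisors*, Cambridge University Press, 1988.

[8] D. R. Heath-Brown, *Pair correlation for fractional parts of $\alpha n^2$*, Math. Proc. Cambridge Philos. Soc. 148 (2010); arXiv:0904.0714.

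[9] T. Hille, *On the $\sigma$-pair correlation density of quadratic sequences modulo one*, arXiv:2203.06266.

[10] C. Hooley, *On the representation of a number as the sum of two squares and a prime*, Acta Math. 97 (1957).

[11] C. Hooley, *On a new technique and its applications to the theory of numbers*, Proc. London Math. Soc. 38 (1979).

[12] D. Koukoulopoulos, T. Tao, *An upper bound on the mean value of the Erdős–Hooley Delta function*, Proc. London Math. Soc. 127 (2023).

[13] J. Marklof, A. Strömbergsson, *Equidistribution of Kronecker sequences along closed horocycles*, Geom. Funct. Anal. 13 (2003).

[14] A. M. Odlyzko, *On subspaces spanned by random selections of $\pm1$ vectors*, J. Combin. Theory Ser. A 47 (1988).

[15] Z. Rudnick, P. Sarnak, *The pair correlation function of fractional parts of polynomials*, Comm. Math. Phys. 194 (1998).

[16] Z. Rudnick, P. Sarnak, A. Zaharescu, *The distribution of spacings between the fractional parts of $n^2\alpha$*, Invent. Math. 145 (2001).

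[17] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. Reine Angew. Math. 313 (1980).

[18] J. L. Truelsen, *Divisor problems and the pair correlation for the fractional parts of $n^2\alpha$*, arXiv:0908.4389.
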